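\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Almost Periodicity of Reflectionless Potentials]{A Characterization of Almost Periodicity for Reflectionless Schr\"odinger Operators via Double Commutation}
\author{Claude}
\date{Autonomous unpublished manuscript}


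\begin{abstract}
Damanik and Yuditskii showed, for a class of Widom sets $E$ with rationally independent frequencies, that the reflectionless potentials with spectrum $E$ are all almost periodic if the Direct Cauchy Theorem (DCT) holds in $\C\setminus E$, and that none of them is if it fails.

We consider an arbitrary essentially closed spectrum whose gaps have finite total length, and we assume neither the Widom condition nor anything about the frequencies. We prove that all reflectionless potentials are almost periodic if and only if $E$ is a Widom set satisfying DCT. We also show that the all-or-none alternative for independent frequencies persists outside the Widom class. The proofs measure how double commutation moves the zeros of a Weyl solution and how it acts on the fibers of the Abel map.

The appendix contains a Widom set without DCT that carries a limit-periodic reflectionless potential. Thus the all-or-none alternative is false for dependent frequencies.
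\end{abstract}

\maketitle

\section{Introduction}\label{s.1}

\subsection{Motivation and Background}

Let $L_q=-\frac{d^2}{dx^2}+q$ act in $L^2(\R)$, with $q$ real, bounded and continuous. By Kotani theory, an ergodic operator of this form is reflectionless on the essential support of its absolutely continuous spectrum. The Kotani-Last conjecture predicted that the potential is almost periodic whenever this spectrum is non-empty. It was disproved by Avila \cite{A15} and, for Jacobi matrices, by Volberg and Yuditskii \cite{VY14}; see also You and Zhou \cite{YZ15}. This leaves the question of which spectra $E$ do force reflectionless potentials to be almost periodic.

Sufficient conditions go back to Sodin and Yuditskii \cite{SY95,SY97}. They treated homogeneous sets, and their method applies to Widom sets for which the Direct Cauchy Theorem (DCT) holds; see \cite{BLY,EVY19}. In that case an Abel map conjugates translation of the potential to a linear flow on a compact group of characters.

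A partial converse was found in \cite{VY14} for Jacobi matrices. Damanik and Yuditskii \cite{DY16} proved it for continuum Schr\"odinger operators whose gaps increase to a single finite point, and Davis, Emilsd\'ottir, Li and Liang \cite{DELL} treated Dirac operators. These results say that no reflectionless operator is almost periodic if DCT fails, and they have two hypotheses in common. The set $E$ must be a Widom set, so that the Abel map exists. Its frequencies must be rationally independent, so that the linear flow fills the whole character group, over almost every point of which the Abel map is known to be injective.

Both hypotheses raise questions. It is suggested in \cite{VY14} that the Widom condition may be only technical. Dependent frequencies include all quasi-periodic and limit-periodic cases with infinitely many gaps. The program of Damanik, Luki\'c, Volberg and Yuditskii \cite{DLVY} on the Deift conjecture asks for a Widom set without DCT that carries an almost periodic potential. More recently, Li \cite{Li26} has studied singular continuous reflectionless measures on Widom sets, and Damanik, Li and Strungaru \cite{DLS} have studied almost periodicity properties of reflectionless potentials on Widom sets, including sets without DCT.

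The purpose of this paper is to remove both hypotheses and to determine what is left of the dichotomy without them.

\subsection{Setting and Main Results}

Throughout,
\begin{equation}\label{e.E}
E=[0,\infty)\setminus\bigcup_{j\ge1}(a_j,b_j),\qquad \Lambda:=\sum_j(b_j-a_j)<\infty,\qquad 0\in E,
\end{equation}
is essentially closed: an open interval that meets $E$ meets it in a set of positive measure. The gaps $(a_j,b_j)$ are listed in any order, and $E$ may be a Cantor set. Finiteness of $\Lambda$ is the standing assumption of \cite{SY95}. It says that the trace formula \eqref{e.trace} converges for every choice of Dirichlet data.

Let $q(E)$ be the set of bounded continuous $q$ such that $\sigma(L_q)=E$ and the half-line Weyl functions obey $m_+(t+i0)=-\overline{m_-(t+i0)}$ for almost every $t\in E$. We give $q(E)$ the topology of locally uniform convergence and write $T_xq=q(\cdot+x)$. Almost periodicity is meant in the sense of Bohr unless stated otherwise.

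Let $\cD=\C\setminus E$, with Green function $G(\lambda,\xi)$ and harmonic measure $\omega(\lambda,\cdot)$, and put $G(\lambda)=G(\lambda,-1)$. The domain is regular if $G$ vanishes continuously on $E\cup\{\infty\}$. A possibly multivalued function on $\cD$ is of Smirnov class if its lift to the universal cover is a bounded analytic function divided by a bounded outer function. We write
$$
\|F\|_p^p=\frac1{2\pi}\int_E\big(|F(t+i0)|^p+|F(t-i0)|^p\big)\frac{dt}{t+1}.
$$

\begin{defi}
We call $E$ a \emph{Widom set} if $\cD$ is regular and $\sum_j\sup_{(a_j,b_j)}G<\infty$. A Widom set \emph{satisfies DCT} if every single-valued $F$ of Smirnov class with $\|F\|_1<\infty$ obeys
\begin{equation}\label{e.dct}
F(-1)=\frac1{2\pi i}\oint_{\partial\cD}\frac{F(\lambda)\,d\lambda}{\lambda+1}.
\end{equation}
\end{defi}

After the substitution $z=1/(\lambda+1)$ this is the definition used in \cite{DY16,VY14}. Our main theorem is the following.

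\begin{theorem}\label{t.main}
Let $E$ be an essentially closed set of the form \eqref{e.E}. The following are equivalent.
\begin{itemize}
\item[(i)] Every $q\in q(E)$ is almost periodic.
\item[(ii)] $E$ is a Widom set and satisfies DCT.
\end{itemize}
\end{theorem}

The implication (ii)$\Rightarrow$(i) is due in substance to Sodin and Yuditskii. The converse is the new part, and we make no assumption about singular spectrum in proving it.

To state the dichotomy, suppose that $\cD$ is regular. The positive harmonic functions in $\cD$ that vanish on $E$ and are symmetric under conjugation are the multiples of one function $M$, the Martin function. Since $\Lambda<\infty$, we may normalize it by $M(\lambda)\sim\sqrt{-\lambda}$ as $\lambda\to-\infty$. Then $M=\Im\Theta$, where $\Theta$ maps $\C_+$ conformally onto a comb: the first quadrant with the slits $\omega_j+i(0,h_j]$ removed \cite{EY12}. The $\omega_j$ are the \emph{frequencies} of $E$. The \emph{gap labels} of an almost periodic $q\in q(E)$ are the values of its integrated density of states in the gaps $(a_j,b_j)$.

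\begin{theorem}\label{t.dichotomy}
If $q(E)$ contains an almost periodic potential with rationally independent gap labels, then $E$ is a Widom set satisfying DCT, and $q(E)$ is the hull of that potential.

In particular, suppose that $\cD$ is regular, its harmonic measure is absolutely continuous, and the frequencies are rationally independent. Then:
\begin{itemize}
\item[(a)] If $E$ is a Widom set satisfying DCT, all $q\in q(E)$ are almost periodic.
\item[(b)] In every other case, no $q\in q(E)$ is almost periodic.
\end{itemize}
\end{theorem}

Harmonic measure is absolutely continuous for every Widom set, so this contains the main theorem of \cite{DY16}. It also gives counterexamples to the Kotani-Last conjecture that can be recognized directly from the comb.

\begin{coro}\label{c.main}
Let $E$ be given by a comb with rationally independent frequencies $\omega_j\uparrow\omega_*<\infty$ and with heights $h_j\to0$, $\sum h_j=\infty$. Then every $q\in q(E)$ has purely absolutely continuous spectrum and none is almost periodic. Hence every ergodic measure on $q(E)$ violates the Kotani-Last conjecture.
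\end{coro}

One might hope to delete independence from (b) as well. This is impossible, even for the sets considered in \cite{DY16}.

\begin{theorem}\label{t.example}
There is a comb with rational frequencies $\omega_j\uparrow2$ and $\sum h_j<\infty$ whose set $E$ is a Widom set without DCT, and such that $q(E)$ contains a limit-periodic potential.
\end{theorem}

By Theorem~\ref{t.main}, this $q(E)$ also contains potentials that are not almost periodic. The necessity of DCT in Theorem~\ref{t.main} rests on the next result, in which $\cA$ is the Abel map of Section~\ref{s.3}.

\begin{theorem}\label{t.fibers}
Let $E$ be a Widom set and $\mu$ any translation invariant probability measure on $q(E)$. Then $\cA^{-1}(\cA(q))=\{q\}$ for $\mu$-almost every $q$. Consequently, every ergodic measure on $q(E)$ is isomorphic to a linear flow on a compact abelian group, and every $q\in q(E)$ is almost periodic in the sense of Weyl.
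\end{theorem}

Almost everywhere injectivity with respect to Haar measure on the full character group is \cite[Theorem~6.2]{VY14}. For dependent frequencies, every orbit closure is a null set for that measure. Only excerpts of \cite{DLS} were available to us. Its results may overlap with Theorem~\ref{t.fibers}, and we claim no priority where they do.

\begin{remark}
For dependent frequencies we do not know whether the potential that violates (i) can always be chosen generic for an ergodic measure.
\end{remark}

\subsection{Structure of the Paper}

Section~\ref{s.2} introduces the double commutation maps, which reverse one sign of a divisor and commute with translations. In Section~\ref{s.3} we show that for a Widom set the average effect of such a map is controlled by the Green function, and we deduce Theorem~\ref{t.fibers}. In Section~\ref{s.4} we prove a matching lower bound for its effect on the zeros of a Weyl solution. This turns bounded rotation into the Widom condition. Section~\ref{s.5} contains the proofs of Theorems~\ref{t.main} and \ref{t.dichotomy} and of Corollary~\ref{c.main}. Theorem~\ref{t.example} is proved in the appendix.

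\section{The Action of Double Commutation on $q(E)$}\label{s.2}

\subsection{Weyl Functions and Divisors}

Let $\psi_\pm(x,\lambda)$ be the solutions of $-\psi''+q\psi=\lambda\psi$ that are square integrable at $\pm\infty$, and let
$$
m_\pm(q;\lambda)=\pm\frac{\psi_\pm'(0,\lambda)}{\psi_\pm(0,\lambda)},\qquad g(q;\lambda)=-\frac1{m_+(q;\lambda)+m_-(q;\lambda)}.
$$
The pair $m_\pm$ determines $q$. We recall some standard facts \cite{C89,SY95}. A bounded continuous potential lies in $q(E)$ if and only if each of its translates $q$ satisfies
\begin{equation}\label{e.product}
g(q;\lambda)=\frac1{2\sqrt{-\lambda}}\prod_j\frac{x_j-\lambda}{\sqrt{(a_j-\lambda)(b_j-\lambda)}}
\end{equation}
with some $x_j=x_j(q)\in[a_j,b_j]$. If $x_j\in(a_j,b_j)$, exactly one of $m_\pm$ has a pole at $x_j$, and we set $\varepsilon_j=\pm1$ accordingly. The functions $m_\pm$ have no other poles in $\cD$. The \emph{divisor} $\{(x_j,\varepsilon_j)\}$ is a point of the product $D(E)$ of the circles obtained by doubling the gaps. The trace formula reads
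\begin{equation}\label{e.trace}
q(0)=\lim_{\lambda\to-\infty}2\lambda\big(2\sqrt{-\lambda}\,g(q;\lambda)-1\big)=\sum_j(a_j+b_j-2x_j),
\end{equation}
so $|q|\le\Lambda$. For $\lambda\le-1$ the solutions $\psi_\pm$ have no zeros, so their logarithmic derivatives are global solutions of the Riccati equation. Together with \eqref{e.product} this gives
\begin{equation}\label{e.bounds}
|m_\pm(q;\lambda)|\le\sqrt{\Lambda-\lambda},\qquad e^{-\Lambda/2}\le2\sqrt{-\lambda}\,g(q;\lambda)\le e^{\Lambda/2}\qquad(\lambda\le-1).
\end{equation}
We write $E^{(n)}$ for the finite-gap set obtained by closing all gaps with $j>n$.

\begin{lemma}\label{l.basic}
{\rm (a)} $q(E)$ is compact, and $m_\pm$ and the divisor depend continuously on $q$.

{\rm (b)} For any $\xi_j\in(a_j,b_j)$, some $q\in q(E)$ has the divisor $\{(\xi_j,+1)\}$.

{\rm (c)} At most one $q\in q(E)$ has $x_j=a_j$ for all $j$.
\end{lemma}

\begin{proof}
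Let $X$ be the union of $q(E)$ and all $q(E^{(n)})$. The limit in \eqref{e.trace} is uniform on $X$, because $\log(2\sqrt{-\lambda}\,g)$ is the Cauchy transform of a function bounded by $1/2$ and supported in the gaps of $E$. For fixed $\lambda\le-1$, the derivative of $g(T_xq;\lambda)$ in $x$ is $g\,(m_+-m_-)$, which is bounded on $X$ by \eqref{e.bounds}. So $X$ is bounded and equicontinuous. Locally uniform convergence of bounded potentials implies convergence of the Weyl functions, and \eqref{e.product} passes to the limit. This proves (a).

For (b), take a limit point of the finite-gap potentials with divisors $\{(\xi_j,+1)\}_{j\le n}$. The function $m_-$ of the limit is still analytic in the gaps.

In (c) we have $0\le\arg g\le\pi/2$ in $\C_+$. Hence the measure of the Herglotz function $-1/g=m_++m_-$ is absolutely continuous, and so are those of $m_\pm$. By reflectionlessness the latter two are equal. Since $m_\pm=-\sqrt{-\lambda}+o(1)$ at $-\infty$, it follows that $m_\pm=-1/(2g)$.
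\end{proof}

\subsection{Double Commutation}

Let $\xi$ lie in a gap and let $u=\psi_+(\cdot,\xi)$ be real. Put
\begin{equation}\label{e.phi}
\kappa(x)=\int_x^\infty u^2,\qquad\varphi=\frac{u^2}{\kappa}=-(\log\kappa)',\qquad\cC_\xi q=q+2\varphi'.
\end{equation}
We write $\varphi_\xi(q)=\varphi(0)$, so that $\varphi(x)=\varphi_\xi(T_xq)$.

\begin{lemma}\label{l.local}
We have $\varphi\le C$ and $u'^2/\kappa\le C(1+\xi)$, with $C$ depending only on an upper bound for $\Lambda$. If $I$ is an interval of length $\delta$ within distance $\ell$ of $x$, then $\varphi(x)\le C_{\delta,\ell}\int_I\varphi$. The constants do not depend on $q$ or $\xi$.
\end{lemma}

\begin{proof}
The function $e=u^2+u'^2/(1+\xi)$ satisfies $|e'|\le(1+\Lambda)e$. Multiplying the equation by $u$ times a cutoff supported in $I$ shows that the integral of $u'^2$ over the middle third of $I$ is at most $C_\delta(1+\xi)\int_Iu^2$. Hence $e(x)\le C_{\delta,\ell}\int_Iu^2$. Taking $I=[x,x+1]$ gives the first two bounds. Since $\varphi\le C$, the function $\kappa$ changes by a bounded factor over bounded distances, and the third bound follows.
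\end{proof}

Let $\psi$ be a solution for $q$ at energy $\lambda\ne\xi$, and put $W=u\psi'-u'\psi$. Differentiation shows that the formula
\begin{equation}\label{e.transform}
\begin{pmatrix}\tilde\psi\\ \tilde\psi'-\varphi\tilde\psi\end{pmatrix}=\begin{pmatrix}\psi\\ \psi'\end{pmatrix}+\frac{W}{(\xi-\lambda)\kappa}\begin{pmatrix}u\\u'\end{pmatrix}
\end{equation}
defines a solution $\tilde\psi$ for $\cC_\xi q$ at the same energy. This is the classical double commutation method. Its use for reversing the sign of a Dirichlet eigenvalue is discussed by Gesztesy, Simon and Teschl \cite{GST96}.

\begin{lemma}\label{l.flip}
The map $\cC_\xi$ sends $q(E)$ continuously into itself and commutes with translations, and \eqref{e.transform} sends Weyl solutions to Weyl solutions. The function $u$ has a zero. If $u(0)=0$, that is, if $(\xi,+1)$ belongs to the divisor of $q$, then
\begin{equation}\label{e.flip}
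m_\pm(\cC_\xi q;\lambda)=m_\pm(q;\lambda)\mp\frac{\tau}{\xi-\lambda},\qquad\tau=\frac{u'(0)^2}{\kappa(0)}.
\end{equation}
In this case the divisor changes only in that $(\xi,+1)$ becomes $(\xi,-1)$.
\end{lemma}

\begin{proof}
We have $\varphi'=2uu'/\kappa+\varphi^2$. By Lemma~\ref{l.local}, $\cC_\xi q$ is bounded and the linear map \eqref{e.transform} is bounded in $x$, so it preserves square integrability on half-lines. On $[0,\infty)$ the function $u$ is proportional to $(L_q-\xi)^{-1}f$ for a suitable $f$ supported in $[-1,0]$. Strong resolvent convergence therefore shows that $(u,u')/\sqrt\kappa$ depends continuously on $q$, up to sign. Hence $\varphi_\xi$ and $\cC_\xi$ are continuous.

Since $\xi>\inf\sigma(L_q)$, the solution $u$ has a zero, and we may translate it to the origin. Then \eqref{e.transform} gives \eqref{e.flip}. As $\tau/(\xi-\lambda)$ is the principal part of $m_+$ at $\xi$, the pole is moved from $m_+$ to $m_-$. The function $g$ and the reflectionless identity are unchanged, and the Weyl matrix remains analytic in $\cD$. Thus $\cC_\xi q\in q(E)$.
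\end{proof}

We also recall that when $u(0)=0$, the Dirichlet eigenvalue $x_j(T_xq)$ passes through $\xi$ at $x=0$ with velocity $\tau>0$.

For $\lambda$ in a gap, let $n(q;x,\lambda)$ be the number of zeros of $\psi_+(\cdot,\lambda)$ in $(0,x]$.

\begin{lemma}\label{l.interlace}
Suppose that $u(0)=0$, that $\lambda\ne\xi$ lies in a gap, and that $\psi=\psi_+(\cdot,\lambda)$ is real. For $x\ge0$,
$$
d(x,\lambda):=\sgn(\xi-\lambda)\big(n(\cC_\xi q;x,\lambda)-n(q;x,\lambda)\big)\in\{0,1\},
$$
and $d(x,\lambda)=1$ whenever $\psi(x)\tilde\psi(x)<0$.
\end{lemma}

\begin{proof}
Write $(\psi,\psi')=r(\sin\theta,\cos\theta)$ and $(\tilde\psi,\tilde\psi'-\varphi\tilde\psi)=\tilde r(\sin\tilde\theta,\cos\tilde\theta)$. Both angles increase when they meet $\pi\Z$, so the zero counts are the increments of $\lfloor\theta/\pi\rfloor$ and $\lfloor\tilde\theta/\pi\rfloor$. By \eqref{e.transform},
$$
r\tilde r\sin(\tilde\theta-\theta)=\frac{W^2}{(\xi-\lambda)\kappa},
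$$
and the two vectors coincide when $W=0$. We can therefore choose continuous angles with $\sgn(\xi-\lambda)(\tilde\theta-\theta)\in[0,\pi)$. At the origin $\tilde\psi=\psi$, so the two integer parts agree there. Both claims follow.
\end{proof}

For an invariant probability measure $\mu$ on $q(E)$, let $L_\mu(\lambda)$ be the averaged Lyapunov exponent. It is non-negative and subharmonic in $\C$, it is harmonic in $\cD$, and $\Re\sqrt{-\lambda}\le L_\mu\le\Re\sqrt{-\lambda}+C$. It vanishes almost everywhere on $E$ by the Ishii-Pastur theorem. In the ergodic case its harmonic conjugate gives the rotation number. See \cite{JM82,PF92} for these facts.

\begin{lemma}\label{l.lyap}
We have $\int\varphi_\xi\,d\mu=2L_\mu(\xi)$, and $L_\mu$ dominates the Martin function $M_n$ of $E^{(n)}$. If $\cD$ is regular and its harmonic measure is absolutely continuous, then $L_\mu=M$.
\end{lemma}

\begin{proof}
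The quotient $\kappa/(u^2+u'^2)$ is a positive continuous function of $T_xq$, so it is bounded above and below. Since $\int_0^X\varphi=\log(\kappa(0)/\kappa(X))$, the first claim follows. The function $M_n-L_\mu$ is harmonic and bounded above off $E^{(n)}$, and it has non-positive boundary values. Hence it is non-positive.

In the last case, $L_\mu-M$ is bounded above because $M\ge\Re\sqrt{-\lambda}$. By upper semicontinuity of $L_\mu$, its upper limit is non-positive at almost every boundary point for harmonic measure. So $0\le M-L_\mu\le M$. Thus $M-L_\mu$ is a multiple of $M$, and the behavior at $-\infty$ shows that it is zero.
\end{proof}

\section{The Fibers of the Generalized Abel Map}\label{s.3}

In this section $E$ is a Widom set.

\subsection{Facts from Function Theory}

Let $\Gamma^*$ be the character group of the fundamental group of $\cD$, written additively. We identify it with a product of copies of $\R/\Z$ by evaluating on loops $\gamma_k$ around the sets $E_k=E\cap[0,a_k]$. Let $B_\xi$ be the Blaschke product with $|B_\xi|=e^{-G(\cdot,\xi)}$, where $B_\xi=1$ for $\xi\in E$. Its character $\beta_\xi$ has coordinates $\omega(\xi,E_k)$. We write $x\eta$ for the character of $e^{-ix\Theta}$, so that $\eta_k=\pm\omega_k/\pi$.

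Let $c_j$ be the point where $G$ attains its maximum on the $j$-th gap. Put $R_q=g(q;\cdot)/g(q;-1)$, and let $R_0$ be the same normalized product \eqref{e.product} with $x_j=c_j$. We use two known results.

\begin{itemize}
\item[(W1)] We have $2\,\partial G/\partial\lambda=-R_0/(\lambda+1)$. The harmonic measure at $-1$ is absolutely continuous, and on $\partial\cD$ it equals $d\omega=R_0\,d\lambda/(2\pi i(\lambda+1))$. See \cite{SY97,Y18}.
\item[(W2)] Let $w$ be meromorphic in $\cD$ with $\Im w/\Im\lambda>0$ off the real axis, and suppose its poles satisfy the Blaschke condition. Then $w$ is an outer function times a quotient of Blaschke products. See \cite[Theorem~D]{SY97} and \cite{Ch12}.
\end{itemize}

By (W2), $R_q=O_q\prod_jB_{x_j}$ with $O_q$ outer. Following \cite{SY97}, we consider the Smirnov class function
$$
f_q=O_q^{1/2}\prod_{\varepsilon_j=+1}B_{x_j},\qquad|f_q|=|R_q|^{1/2}\exp\Big(-\frac12\sum_j\varepsilon_jG(\cdot,x_j)\Big),
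$$
and define $\cA(q)\in\Gamma^*$ to be its character. We also put
$$
\Phi(q)=\frac12\sum_j\varepsilon_jG(x_j).
$$
Both $\cA$ and $\Phi$ depend only on the divisor. They are continuous, because by the Widom condition and Harnack's inequality the series converge uniformly in $q$, locally uniformly in $\cD$.

The function $g$ is the Cauchy transform of a positive measure whose absolutely continuous part has density $|g|/\pi$ on $E$. Therefore
\begin{equation}\label{e.fq}
\|f_q\|_2\le1,\qquad|f_q(-1)|=e^{-\Phi(q)}.
\end{equation}
The reflected potential $q^-(x)=q(-x)$ has all signs $\varepsilon_j$ reversed. Hence $|f_qf_{q^-}|=|R_q|$, and
\begin{equation}\label{e.reflect}
\cA(q^-)=-\cA(q),\qquad\Phi(q^-)=-\Phi(q).
\end{equation}

\subsection{The Action of Translations and Double Commutation}

The next lemma is the usual linearization of the translation flow. We include a proof that uses neither DCT nor absolute continuity of the spectrum.

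\begin{lemma}\label{l.linear}
We have $\cA(T_xq)=\cA(q)+x\eta$. With the normalization $\psi_\pm(0,\lambda)=1$,
\begin{equation}\label{e.Phiflow}
2\Phi(T_xq)-2\Phi(q)+2xM(-1)=-\log\frac{\psi_+(x,-1)}{\psi_-(x,-1)}=\int_0^x\frac{dy}{g(T_yq;-1)}.
\end{equation}
In particular, if $\Phi(T_xp)=\Phi(T_xq)$ for all $x$, then $p=q$.
\end{lemma}

\begin{proof}
Fix $x$, let $c>0$ be given by $c^2=g(T_xq;-1)/g(q;-1)$, and put
$$
s_+=\frac{\psi_+(x,\cdot)\,f_q}{c\,f_{T_xq}},\qquad s_-=\frac{\psi_-(x,\cdot)\,f_{q^-}}{c\,f_{(T_xq)^-}}.
$$
The poles of $\psi_\pm(x,\cdot)$ come from those of $m_\pm(q)$ and its zeros from the poles of $m_\pm(T_xq)$, so $s_\pm$ are analytic. The identity $\psi_+\psi_-=g(T_xq)/g(q)$ gives $|s_+s_-|=1$. Reflectionlessness gives $|\psi_+|=|\psi_-|$ almost everywhere on $E$, so $|s_\pm|=1$ there.

The fundamental solutions at $x$ are $O(e^{|x|\Re\sqrt{-\lambda}})=O(e^{|x|M})$. Thus $e^{i|x|\Theta}\psi_\pm$ is a combination of $1$ and $m_\pm$ with bounded analytic coefficients. By (W2), $e^{i|x|\Theta}s_\pm$ is of Smirnov class, and hence it is bounded by $1$. It follows that $\big|\log|s_+|\big|\le|x|M$. By uniqueness of the Martin function, $\log|s_+|$ is a multiple of $M$.

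To find the multiple, let $\lambda\to-\infty$. Then $\log\psi_+=-x\sqrt{-\lambda}+o(1)$, and $R_q/R_{T_xq}$ has a finite non-zero limit. Each $G(\cdot,x_j)$ is non-negative and harmonic in $\C\setminus[0,\infty)$, so $G(\lambda,x_j)/\sqrt{-\lambda}$ decreases as $\lambda\to-\infty$, and it tends to $0$. By dominated convergence, $\sum_jG(\lambda,x_j)=o(\sqrt{-\lambda})$. The same holds for the divisor of $T_xq$. Hence $|s_\pm|=e^{\mp xM}$.

Comparing characters gives the first claim. Evaluating $s_+/s_-$ at $-1$ gives \eqref{e.Phiflow}. Finally, the function $g(x)=g(T_xq;-1)$ determines $q$ through the identity $4(q+1)g^2=2gg''-g'^2+1$.
\end{proof}

\begin{lemma}\label{l.onto}
We have $\cA(\cC_\xi q)=\cA(q)-\beta_\xi$, and $\cA$ maps $q(E)$ onto $\Gamma^*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.linear} we may translate so that $u(0)=0$. Then $|f_{\cC_\xi q}|=|f_q/B_\xi|$ by Lemma~\ref{l.flip}, which gives the formula.

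The image of $\cA$ is closed, non-empty and invariant under the closed semigroup generated by the $-\beta_\xi$. In a compact group this semigroup is a subgroup. If it were proper, some non-trivial finite integer combination $\sum n_k\omega(\cdot,E_k)$ would take integer values on the gaps. A symmetric harmonic function that is constant on a gap is constant in $\cD$. Its boundary values then force all $n_k$ to vanish, a contradiction.
\end{proof}

The following estimate is used both here and in Section~\ref{s.4}.

\begin{prop}\label{p.mean}
For all $\xi$ in the gaps,
\begin{equation}\label{e.GM}
G(\xi)\asymp\frac{M(\xi)}{1+\xi},
\end{equation}
and for every invariant probability measure $\mu$ on $q(E)$,
\begin{equation}\label{e.mean}
\int|\Phi(\cC_\xi q)-\Phi(q)|\,d\mu(q)\le CG(\xi).
\end{equation}
The constants depend only on an upper bound for $\Lambda$.
\end{prop}

\begin{proof}
Suppose first that $u(0)=0$, so that $\Phi(\cC_\xi q)=\Phi(q)-G(\xi)$. Put $y_\pm(x)=\tilde\psi_\pm(x,-1)/\psi_\pm(x,-1)$. These functions are positive and equal $1$ at the origin. Applying \eqref{e.Phiflow} to $q$ and to $\cC_\xi q$ gives
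$$
\Phi(\cC_\xi T_xq)-\Phi(T_xq)+G(\xi)=\frac12\log\frac{y_-(x)}{y_+(x)}.
$$
By \eqref{e.transform},
$$
y_\pm=1+\frac{\pm\varphi\,m_\pm(T_xq;-1)-uu'/\kappa}{1+\xi},\qquad y_--y_+=\frac{\varphi}{(1+\xi)\,g(T_xq;-1)}.
$$
Lemma~\ref{l.local} and \eqref{e.bounds} show that $y_\pm\le C$. Also $y_+y_-=g(T_x\cC_\xi q;-1)/g(T_xq;-1)$ is bounded below, so $y_\pm\asymp1$. Every orbit contains a potential with $u(0)=0$. Hence for all $q\in q(E)$,
\begin{equation}\label{e.pointwise}
\Phi(\cC_\xi q)-\Phi(q)+G(\xi)\asymp\frac{\varphi_\xi(q)}{1+\xi}.
\end{equation}
By Lemma~\ref{l.lyap}, the right side has integral $2M(\xi)/(1+\xi)$ against every invariant measure. Since $\cC_\xi$ is continuous and commutes with the flow, some invariant measure is also preserved by $\cC_\xi$. Integrating \eqref{e.pointwise} against it gives \eqref{e.GM}. Integrating against $\mu$ then gives \eqref{e.mean}.
\end{proof}

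\subsection{Fibers and DCT}

Put $t_n=\sum_{j>n}G(c_j)$, and let $\nu_n=\sum_{j>n}\beta_{c_j}$ be the character of $\Delta_n=\prod_{j>n}B_{c_j}$. Both $t_n$ and $\nu_n$ tend to zero.

\begin{lemma}\label{l.cauchy}
If $h$ is of Smirnov class with character $-\nu_n$, then $|h(-1)|\le e^{t_n}\|h\|_1$. In particular,
\begin{equation}\label{e.shifted}
\cA(p)=\cA(q)+\nu_n\quad\Longrightarrow\quad\Phi(p)\le\Phi(q)+t_n.
\end{equation}
\end{lemma}

\begin{proof}
Assume $\|h\|_1<\infty$, and write $R_0=O\Delta_0$ with $O$ outer. By (W1), $|h/O|$ has a harmonic majorant whose value at $-1$ is $\|h\|_1$. For a non-critical value $t>0$, the domain $\{G>t\}$ is relatively compact in $\cD$, and its harmonic measure at $-1$ is $d\omega_t=R_0\,d\lambda/(2\pi i(\lambda+1))$. The function $h\Delta_n$ is single-valued, so the classical Cauchy formula gives
$$
e^{-t_n}|h(-1)|\le\int_{G=t}\Big|\frac{h\Delta_n}{R_0}\Big|\,d\omega_t\le\|h\|_1\max_{G=t}\prod_{j\le n}|B_{c_j}|^{-1}.
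$$
The maximum tends to $1$ as $t\downarrow0$. For \eqref{e.shifted}, take $h=f_qf_{p^-}$ and use \eqref{e.fq} and \eqref{e.reflect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.fibers}]
Let $\Phi^+(q)$ be the maximum of $\Phi$ on the fiber of $\cA$ through $q$. Fix $n$, and define $q_n=q$ and $q_j=\cC_{c_j}q_{j-1}$ for $j>n$. By Lemma~\ref{l.onto}, any limit point $q_\infty$ of this sequence has $\cA(q_\infty)=\cA(q)-\nu_n$. So \eqref{e.shifted} yields
$$
0\le\Phi^+(q)-\Phi(q)\le t_n+\Phi(q_\infty)-\Phi(q)\le t_n+\sum_{j>n}|\Phi(q_j)-\Phi(q_{j-1})|.
$$
If $q$ has distribution $\mu$, then each $q_{j-1}$ has an invariant distribution. By \eqref{e.mean},
$$
\int(\Phi^+-\Phi)\,d\mu\le(1+C)t_n.
$$
Letting $n\to\infty$, we see that $\mu$-almost every $q$ maximizes $\Phi$ on its fiber. Applying this to the reflected measure shows that it also minimizes $\Phi$ there. Thus, for almost every $q$, the function $\Phi$ is constant on the fiber through $T_xq$ for every rational $x$. By Lemma~\ref{l.linear}, the fiber through $q$ is $\{q\}$.

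Let $\mathcal G$ be the closure of $\R\eta$ in $\Gamma^*$. An ergodic measure projects to Haar measure on a coset of $\mathcal G$, and we have just shown that this projection is an isomorphism. Conversely, the preimage of any coset is compact, invariant and non-empty, so it carries an invariant measure. Therefore
\begin{equation}\label{e.coset}
\text{on every coset of $\mathcal G$, almost every fiber of $\cA$ is a single point.}
\end{equation}
The maximum and the minimum of $p(0)$ over the fiber are, respectively, upper and lower semicontinuous on the coset, and they agree almost everywhere. They can thus be enclosed between continuous functions whose integrals differ by less than any given $\epsilon$. So every $q\in q(E)$ lies between two almost periodic functions whose means differ by less than $\epsilon$. This implies that $q$ is Weyl almost periodic.
\end{proof}

The last result of this section is known in the language of divisors \cite{H83,SY97,VY14}. We give a short proof for potentials.

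\begin{prop}\label{p.dct}
$E$ satisfies DCT if and only if $\cA$ is injective on $q(E)$.
\end{prop}

\begin{proof}
Assume DCT and let $\cA(p)=\cA(q)$. Then $f_qf_{p^-}$ is single-valued, and \eqref{e.dct} and \eqref{e.fq} give $\Phi(p)\le\Phi(q)$. By symmetry, equality holds. The same applies to $T_xp$ and $T_xq$, so $p=q$.

Conversely, suppose that $\cA$ is injective. It is then a homeomorphism onto $\Gamma^*$, and we may regard $\Phi$ as a continuous odd function on $\Gamma^*$. Let $f$ be of Smirnov class with character $\alpha$. Apply Lemma~\ref{l.cauchy} to $ff_{p^-}$, where $\cA(p)=\alpha+\nu_n$, and let $n\to\infty$. This gives
$$
|f(-1)|\le e^{-\Phi(\alpha)}\|f\|_2.
$$
Let $F\not\equiv0$ be single-valued and of Smirnov class, with $\|F\|_1<\infty$. Taking the square root of its outer factor, we write $F=f_1f_2$ with opposite characters and $\|f_1\|_2^2=\|f_2\|_2^2=\|F\|_1$. Hence $|F(-1)|\le\|F\|_1$. For the function $R_0+zF$ with $z\in\C$, this inequality reads
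$$
|1+zF(-1)|\le\int_{\partial\cD}|1+zF/R_0|\,d\omega.
$$
Equality holds at $z=0$. Differentiating there in every direction gives $F(-1)=\int(F/R_0)\,d\omega$, which is \eqref{e.dct}.
\end{proof}

\section{From Bounded Rotation to the Widom Condition}\label{s.4}

We return to a general $E$ and assume that it has at least one gap. Let $\lambda_0$ be the midpoint of the first gap. Let $K$ and $K'$ be the closed intervals centered at $\lambda_0$ whose lengths are one half and one quarter of the length of that gap.

\begin{lemma}\label{l.lower}
There is $c>0$ with the following property. If $\xi$ lies in a gap other than the first and $(\xi,+1)$ belongs to the divisor of $q\in q(E)$, then the function $d$ of Lemma~\ref{l.interlace} obeys
$$
\liminf_{X\to\infty}\frac1X\int_0^X\!\!\int_Kd(x,\lambda)\,d\lambda\,dx\ge c\,G(\xi).
$$
\end{lemma}

\begin{proof}
All constants below are independent of $q$ and $\xi$. We first show that
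\begin{equation}\label{e.avg}
\liminf_{X\to\infty}\frac1X\int_0^X\varphi\,dx\ge c(1+\xi)G(\xi).
\end{equation}
The lower limit equals $\int\varphi_\xi\,d\mu$ for some invariant measure $\mu$. By Lemma~\ref{l.lyap} it is at least $2M_n(\xi)$ for all large $n$. Apply \eqref{e.GM} to the Widom sets $E^{(n)}$, whose total gap lengths are at most $\Lambda$. Their Green functions increase to $G$, and \eqref{e.avg} follows.

Let $P$ be the compact set of $p\in q(E)$ with $x_1(p)\in K'$ and $\varepsilon_1(p)=+1$. Uniformly for $p\in P$ and $\lambda\in K$,
$$
m_+(p;\lambda)=\frac{\tau(p)}{x_1(p)-\lambda}+O(1),\qquad\tau(p)\ge c.
$$
We also have $|\xi-\lambda|\asymp1+\xi$ for $\lambda\in K$. If $T_xq\in P$, then \eqref{e.transform} and Lemma~\ref{l.local} give
$$
\frac{\tilde\psi(x)}{\psi(x)}=1+\frac{\varphi\,m_+(T_xq;\lambda)-uu'/\kappa}{\xi-\lambda}=\frac{\varphi(x)\,\tau(T_xq)}{(x_1(T_xq)-\lambda)(\xi-\lambda)}+O(1).
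$$
This is negative on a subinterval of $K$ adjacent to $x_1(T_xq)$ whose length is at least $c\varphi(x)/(1+\xi)$. By Lemma~\ref{l.interlace},
\begin{equation}\label{e.onP}
\int_Kd(x,\lambda)\,d\lambda\ge\frac{c\,\varphi(x)}{1+\xi}\qquad\text{whenever }T_xq\in P.
\end{equation}

The set $P$ is a neighborhood of the compact set $Z=\{x_1=\lambda_0,\ \varepsilon_1=+1\}$. Every orbit meets $Z$, because $\psi_+(\cdot,\lambda_0)$ has a zero. Choose $\delta>0$ and an open set $U\supset Z$ with $T_tU\subset P$ for $0\le t\le\delta$. Finitely many translates of $U$ cover $q(E)$. So there is $\ell$ such that every interval of length $\ell$ contains an interval $I$ of length $\delta$ on which $T_xq\in P$. By Lemma~\ref{l.local}, $\int_I\varphi$ is at least a fixed fraction of the integral of $\varphi$ over the longer interval. Now combine \eqref{e.onP} with \eqref{e.avg}.
\end{proof}

Let $\theta_q$ be the Pr\"ufer angle of $\psi_+(\cdot,\lambda_0)$, and define the deviation from uniform rotation by
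$$
\dev(q)=\inf_{\rho\in\R}\,\sup_{x\ge0}|\theta_q(x)-\theta_q(0)-\pi\rho x|.
$$
Since $\theta_q(x)-\theta_q(0)$ is continuous in $q$, the sets $\{\dev\le Q\}$ are closed.

If $q$ is almost periodic, so is $e^{2i\theta_q(x)}$, because it is a continuous function of $T_xq$. By Bohr's theorem on the argument of an almost periodic function, $\theta_q(x)$ is a linear function plus an almost periodic one. Hence
\begin{equation}\label{e.bohr}
\text{$\dev$ is bounded on the hull of any almost periodic $q\in q(E)$.}
\end{equation}

For the rest of the paper, fix points $\xi_j\in(a_j,b_j)$ with $G(\xi_j)\ge\frac12\sup_{(a_j,b_j)}G$. For a finite set $S$ of indices, let $q_S$ be the result of applying the maps $\cC_{\xi_j}$, $j\in S$, to $q$.

\begin{prop}\label{p.widom}
Suppose that $j_0\ge1$, that $q\in q(E)$ has $(x_j,\varepsilon_j)=(\xi_j,+1)$ for all $j>j_0$, and that $\dev(q_S)\le Q<\infty$ for all finite sets $S$ of indices greater than $j_0$. Then $E$ is a Widom set.
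\end{prop}

\begin{proof}
Take $S$ such that all its gaps lie on the same side of the first gap, and apply the maps $\cC_{\xi_j}$ one at a time. By Lemma~\ref{l.flip}, each step leaves the other points of the divisor unchanged, so Lemma~\ref{l.lower} applies at every step. By Lemma~\ref{l.interlace}, all steps change the zero count in the same direction. Therefore
\begin{equation}\label{e.total}
\liminf_{X\to\infty}\frac1X\int_0^X\!\!\int_K|n(q_S;x,\lambda)-n(q;x,\lambda)|\,d\lambda\,dx\ge c\sum_{j\in S}G(\xi_j).
\end{equation}

The integrand is at most $|S|$, so $q$ and $q_S$ have the same rotation number at $\lambda_0$. The bound on $\dev$ then shows that the integrand is at most $2Q/\pi+2$ at $\lambda=\lambda_0$. For fixed $y$, the function $\psi_+(y,\cdot)$ vanishes at most once in the first gap, so the integer part of its Pr\"ufer angle over $\pi$ varies by at most $1$ there. Hence each zero count changes by at most $2$ as $\lambda$ moves in $K$. The left side of \eqref{e.total} is thus at most $(2Q/\pi+6)|K|$, whatever $S$ is. Treating the two sides separately, we obtain $\sum_j\sup_{(a_j,b_j)}G<\infty$.

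It remains to prove regularity. Extend $G$ subharmonically across $E$, and suppose that $t\in E$ is irregular. Then $G(t)>0$, and the set $E\cup\{G<G(t)/2\}$ is thin at $t$. A set that is thin at $t$ misses arbitrarily small circles centered at $t$ \cite{R95}. So there are $r_k\downarrow0$ with $t\pm r_k\notin E$ and $G(t\pm r_k)\ge G(t)/2$. Only finitely many components of $\R\setminus E$ contain such values of $G$. Hence $t$ is an endpoint of a component on each side, that is, an isolated point of $E$. This is impossible, since $E$ is essentially closed. The same argument with large circles shows that $\infty$ is regular.
\end{proof}

\section{Proof of the Main Theorems and Corollary}\label{s.5}

We use the following consequence of \eqref{e.coset}. For a Widom set $E$,
\begin{equation}\label{e.apinjective}
\text{two almost periodic potentials $p,q$ with $\cA(p)=\cA(q)$ coincide.}
\end{equation}
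The argument is that of \cite{DY16,VY14}, now carried out on a coset. Choose $y_k\in\R$ such that $\cA(q)+y_k\eta$ converges to a point whose fiber is a single potential $r$. Then $T_{y_k}p$ and $T_{y_k}q$ converge to $r$ locally uniformly. By almost periodicity they converge uniformly, and so $\|p-q\|_\infty=0$.

\begin{proof}[Proof of Theorem~\ref{t.main}]
If (ii) holds, then Proposition~\ref{p.dct} and Lemma~\ref{l.linear} show that $\cA$ is a homeomorphism conjugating translation to a linear flow on $\Gamma^*$. This gives (i).

Assume (i). We first show that $E$ is a Widom set, which is clear if there are finitely many gaps. By Lemma~\ref{l.basic}(b), some $q\in q(E)$ has the divisor $\{(\xi_j,+1)\}$. For finite $S\subset\{2,3,\dots\}$, formula \eqref{e.flip} gives
$$
m_\pm(q_S;\lambda)=m_\pm(q;\lambda)\mp\sum_{j\in S}\frac{\tau_j}{\xi_j-\lambda}.
$$
By \eqref{e.bounds}, $\sum_j\tau_j/(1+\xi_j)<\infty$. The right side therefore makes sense for all subsets $S$, and it is continuous in $S$ for the product topology. The map $p\mapsto(m_+,m_-)$ is a continuous injection on the compact space $q(E)$. Hence $S\mapsto q_S$ extends to a continuous map from the Cantor space of all subsets into $q(E)$.

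By (i) and \eqref{e.bohr}, this Cantor space is the union of the closed sets $\{S:\dev(q_S)\le Q\}$, $Q=1,2,\dots$. By Baire's theorem, one of them contains a cylinder $\{S:S\cap[2,j_0]=S_0\}$. Proposition~\ref{p.widom}, applied to $q_{S_0}$, shows that $E$ is a Widom set.

Now \eqref{e.apinjective} shows that $\cA$ is injective, and Proposition~\ref{p.dct} gives DCT.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dichotomy}]
Let $q$ be almost periodic, with hull $H$ and independent gap labels $\rho_j$. We may assume that $E$ has a gap. The proof has three steps.

In the first step we show that every divisor occurs in $H$. Fix an energy $\lambda$ in the $j$-th gap. The $j$-th point of the divisor of $T_xq$ passes through $(\lambda,+1)$ exactly at the zeros of $\psi_+(\cdot,\lambda)$, and always in the same direction. These zeros have density $\rho_j$. Parametrize each circle by $\R/\Z$. By Bohr's theorem, the first $n$ points of the divisor are given by $\rho x+w(x)$, where $\rho=(\rho_1,\dots,\rho_n)$ and $w:\R\to\R^n$ is almost periodic.

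Approximate $w$ within $\epsilon$ by a trigonometric polynomial. For a suitable integer $N$, this polynomial has the form $V(\rho x/N,\sigma x/N)$, where $V$ is continuous on a finite-dimensional torus and the entries of $(\rho,\sigma)$ are rationally independent. By Kronecker's theorem, the closure of the orbit comes within $\epsilon$ of $Nt+V(t,0)$ modulo $\Z^n$ for every $t\in\R^n$. The map $t\mapsto Nt+V(t,0)$ is onto $\R^n$ by Brouwer's theorem, since $V$ is bounded. As $n$ and $\epsilon$ are arbitrary and $H$ is compact, the divisor map sends $H$ onto $D(E)$.

In the second step we show that $E$ is a Widom set. For any $\xi$ in a gap, $\cC_\xi H$ is the hull of the almost periodic potential $\cC_\xi q$. By Lemma~\ref{l.interlace} it has the same gap labels. By the first step and Lemma~\ref{l.basic}(c), both $H$ and $\cC_\xi H$ contain the unique potential with $x_j=a_j$ for all $j$. Hulls are minimal, so $\cC_\xi H=H$. Choose $p\in H$ with divisor $\{(\xi_j,+1)\}$. Then $p_S\in H$ for all finite $S$, and \eqref{e.bohr} and Proposition~\ref{p.widom} apply.

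In the third step we show that $q(E)=H$. Let $p\in q(E)$, and choose $r\in H$ with the same divisor. For each $x$, choose $r_x\in H$ with the same divisor as $T_xp$. Then $\cA(r_x)=\cA(T_xp)=\cA(T_xr)$, so $r_x=T_xr$ by \eqref{e.apinjective}. Thus $\Phi(T_xp)=\Phi(T_xr)$ for all $x$, and $p=r$ by Lemma~\ref{l.linear}. All elements of $q(E)$ are therefore almost periodic, and Theorem~\ref{t.main} gives DCT.

It remains to deduce the dichotomy. Part (a) is contained in Theorem~\ref{t.main}. For (b), suppose that some $q\in q(E)$ is almost periodic, and let $\mu$ be the invariant measure on its hull. Lemma~\ref{l.lyap} gives $L_\mu=M$. Passing to harmonic conjugates, we find $\rho_j=\omega_j/\pi$. The gap labels are thus independent, and we are in case (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
The set $E$ is a countable union of non-degenerate closed intervals, and its gaps lie in a bounded set. So $E$ is essentially closed, $\Lambda<\infty$, the domain is regular, and its harmonic measure is absolutely continuous. Since $E$ has positive upper density at each of its points, all reflectionless measures on $E$ are absolutely continuous \cite{PR09}. If $E$ were a Widom set, \eqref{e.GM} would give $\sum h_j<\infty$. Hence Theorem~\ref{t.dichotomy}(b) applies.
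\end{proof}

\appendix

\section{A Limit-Periodic Potential on a Widom Set Without DCT}

We prove Theorem~\ref{t.example}. Let $r_n=2^{1+3n/4}$, and let $N_n$ be powers of $2$, to be chosen inductively. Put $s_n=2^{-n}/N_n$. The $n$-th block of the comb consists of $N_n$ slits of height $r_ns_n$ at the points
$$
2-2^{1-n}+ks_n,\qquad1\le k\le N_n.
$$
We take $N_n$ so large that $s_n$ and $r_ns_n$ decrease and $r_ns_n\le4^{-n}/2$. The slits are numbered from left to right. Let $\Pi_n$ be the comb formed by the first $n$ blocks and $\Pi$ the full comb, with conformal map $\Theta$ and set $E$. Put $\lambda_\infty=\Theta^{-1}(2)$.

The heights have sum $\sum r_n2^{-n}<\infty$. Every point of $E$ lies in a non-degenerate interval contained in $E$, so $\cD$ is regular. By the maximum principle, $G\le CM$ outside a small disk around $-1$. Hence $E$ is a Widom set.

\begin{lemma}\label{l.nodct}
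For every such choice of $N_n$, DCT fails.
\end{lemma}

\begin{proof}
We first estimate the bands. Let $[b_j,a_{j+1}]$ be a band of length $l$ whose right-hand slit lies in block $n$. The rectangle of width $s_n$ and height $r_ns_n$ between the two slits lies in $\Pi$. Its preimage and the mirror image of that preimage form a ring domain of modulus $r_n/2$. This ring separates the band from $\infty$ and from a point of the $j$-th gap. Teichm\"uller's theorem \cite[Chapter~4]{Ah73} gives $e^{\pi r_n}\le16(1+(b_j-a_j)/l)$, and so $l\le32e^{-\pi r_n}(b_j-a_j)$. These bands of block $n$ thus have total length at most $32\Lambda e^{-\pi r_n}$.

Next we locate them. The bound on the heights ensures that $\Pi$ contains the disk $|w-2-i|<1$. Harnack's inequality in this disk gives $\Im\Theta^{-1}(2+iy)\ge cy$ for small $y>0$. Hence $\Im\Theta(\lambda)/\Im\lambda$ has a finite lower limit at $\lambda_\infty$. Fatou's lemma in the Herglotz representation of $\Theta$ then gives $M(\lambda_\infty+it)\le Ct$ for $t>0$. The Riesz measure of $M$ is $d\Theta/\pi$ on $E$, so
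$$
M(\lambda_\infty+it)=\frac1{2\pi}\int_E\log\Big(1+\frac{t^2}{(s-\lambda_\infty)^2}\Big)\,d\Theta(s).
$$
With $I_t=E\cap[\lambda_\infty-t,\lambda_\infty+t]$, it follows that $\Theta(I_t)$ has length at most $Ct$. This has two consequences. The bands of block $n$ are at distance at least $c2^{-n}$ from $\lambda_\infty$. Moreover $\omega(-1,I_t)\le Ct$, since $CM-G$ is non-negative near $E$ and vanishes on $E$, and hence is subharmonic there.

Consider $F(\lambda)=\cos\big((\lambda-\lambda_\infty)^{-1/2}\big)-1$. It is analytic in $\C\setminus\{\lambda_\infty\}$, and $|F|\le2\exp(|\lambda-\lambda_\infty|^{-1/2})$. On $(\lambda_\infty,\infty)$ it is bounded and $O(1/\lambda)$. The integral of $|F|$ over the bands of block $n$ is at most $C\exp(C2^{n/2}-\pi r_n)$, which is summable. So $\|F\|_1<\infty$.

The function $U=\sum_{k\ge1}2^{k/2}\omega(\cdot,I_{2^{-k}})$ is finite at $-1$, so it is the Poisson integral of an integrable boundary function. Since $[\lambda_\infty,\infty)\subset E$, we have $\omega(\lambda,I_t)\ge c$ for $|\lambda-\lambda_\infty|\le t/2$. Therefore $\log^+|F|\le C(1+U)$, and $F$ is of Smirnov class. Its boundary values from the two sides of $E$ agree, so the integral in \eqref{e.dct} vanishes. But $F(-1)>0$.
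\end{proof}

To construct the potential we use the classical finite-gap theory. For a set $E'$ with $m$ gaps, the map
\begin{equation}\label{e.abel}
A_k=\frac12\sum_{j\le m}\varepsilon_j\big(\omega(x_j,E'_k)-\omega(a_j,E'_k)\big)\bmod1,\qquad1\le k\le m,
\end{equation}
is a homeomorphism from $q(E')\simeq D(E')$ onto $(\R/\Z)^m$. Under translation, $A_k$ moves with velocity $\omega_k/\pi$, up to a fixed sign \cite{SY95}. In particular, all reflectionless potentials for $\Pi_n$ have period $\pi/s_n$.

We also use the continuity of conformal maps. The combs below have uniformly locally connected complements. So when they converge, their maps converge uniformly on compact subsets of the closed half-plane \cite[Corollary~2.4]{Po92}. The endpoints of each fixed gap then converge as well.

\begin{lemma}\label{l.step}
Let $E'$ be the set of $\Pi_{n-1}$, with $m$ gaps, and let $q'\in q(E')$. If $N_n$ is large enough, there is a reflectionless potential $p$ for $\Pi_n$ with
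$$
\sup_{x\in\R}|x_j(T_xp)-x_j(T_xq')|\le2^{-n}\qquad(j\le m).
$$
\end{lemma}

\begin{proof}
Write $N=N_n$, and use the superscript $N$ for objects associated with $\Pi_n$. All constants are independent of $N$. As $N\to\infty$, we have $\Pi_n\to\Pi_{n-1}$, and the first $m$ gaps converge to those of $E'$. We identify the corresponding circles by affine maps.

Fix $k\le m$. On the circle through $-1$ and the midpoint of the $k$-th gap of $E'$ with center on $\R$, we have $M^N\ge c$. The maximum principle gives $\omega^N(\cdot,E_k^N)\le M^N/c$ outside this circle. In particular, $\omega^N(\cdot,E_k^N)\le C/N$ on the $N$ new gaps. Closing the new gaps therefore changes this harmonic measure by at most $C/N$, and so it converges uniformly to that of $E'_k$. Consequently, uniformly in the divisor,
$$
A_k^N=A_k(\text{first $m$ points})+U_k+o(1),\qquad U_k=\frac12\sum_{j>m}\varepsilon_j\,\omega^N(x_j,E^N_k).
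$$
Let $\delta>0$. Since $A$ is a homeomorphism, there is $\sigma>0$ such that the following holds for large $N$. If $A_k^N(p)$ is within $\sigma$ of $A_k(r)$ and $|U_k(p)|\le\sigma$ for all $k\le m$, where $r\in q(E')$, then $|x_j(p)-x_j(r)|\le\delta$ for all $j\le m$.

Choose $p$ at random so that $A^N(p)$ is uniformly distributed on its torus. This distribution is translation invariant. The absolute value of the Jacobian of \eqref{e.abel} in the variables $x_j$ does not depend on the signs. Given the $x_j$, the signs are therefore independent and uniform. The sum $U_k$ has $N$ terms of size $O(1/N)$, so Hoeffding's inequality gives
$$
\mathbb P\big(|U_k(T_xp)|>\sigma\big)\le2e^{-c\sigma^2N}
$$
for each $x$. The period $\pi/s_n$ is $O(N)$. With probability tending to $1$, we thus have $|U_k(T_xp)|\le\sigma$ for all $k\le m$ and all $x\in\delta\Z\cap[0,\pi/s_n]$.

The event that $A_k^N(p)$ is within $\sigma$ of $A_k(q')$ for all $k\le m$ has a positive probability that does not depend on $N$. For large $N$, some $p$ lies in both events. The second event persists when $p$ and $q'$ are translated together, because the first $m$ frequencies of the two combs are the same. Hence $|x_j(T_xp)-x_j(T_xq')|\le\delta$ at the chosen points $x$.

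The speed of $x_j$ is $\tau$, or its analog for the left half-line. By Lemma~\ref{l.local} it is bounded independently of $N$. Both potentials have period $\pi/s_n$, so the difference is at most $C\delta$ for all $x$. It remains to take $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.example}]
Start with $q_0=0$, and use Lemma~\ref{l.step} to choose $N_n$ and a periodic reflectionless potential $q_n$ for each $\Pi_n$. For each $j$, the functions $x_j(T_xq_n)$ converge uniformly in $x$ as $n\to\infty$.

Since $\Pi_n\to\Pi$, each gap of $\Pi_n$ converges to the corresponding gap of $E$. The gaps of large index lie in a small neighborhood of $\lambda_\infty$, uniformly in $n$, so their total length is uniformly small. By the trace formula \eqref{e.trace}, the potentials $q_n$ converge uniformly to a limit-periodic potential $q$. The products \eqref{e.product} converge for every translate, and hence $q\in q(E)$. By Lemma~\ref{l.nodct}, the Widom set $E$ does not satisfy DCT.
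\end{proof}

\end{document}
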